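\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Density Classification on Every Infinite Connected Graph\\ of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the density classification problem on infinite graphs, as formulated by Bu\v{s}i\'c, Fat\`es, Mairesse and Marcovici (2013). Each node starts with an independent bit, equal to $1$ with probability $p$. A local rule with no states other than $0$ and $1$ must drive the nodes to $1$ if $p>1/2$ and to $0$ if $p<1/2$. Their solutions apply to grids of dimension at least two and to regular trees.

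We show that, for each bound on the degrees, a single two-state probabilistic cellular automaton solves the problem on all infinite connected graphs, however the edges at each node are numbered. The probability that a node is wrong at time $t$ is at most $C(2p-1)^{-2}t^{-\kappa}$. Here $\kappa>0$ is an absolute constant, and $C$ is uniform over graphs, nodes, and values of $p$ bounded away from $0$ and $1$.

As a consequence, we determine the groups on which the problem can be solved: a countable group admits a density classifier if and only if it is not locally finite. This includes all infinite finitely generated torsion groups, which cannot be reached from lattices, free groups or the line by passing from a subgroup to the group.
\end{abstract}

\section{Introduction}

A recurring question about decentralized systems is whether nodes that have little memory, and see only a bounded neighbourhood, can agree on a global property of their inputs. The question is studied for cellular automata, interacting particle systems and gossip protocols. Its standard test case is \emph{density classification}: each node holds a bit, and all nodes must end up holding the bit that was initially more frequent. That bit is the only memory a node has, so it must serve as input, workspace and output.

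Bu\v{s}i\'c, Fat\`es, Mairesse and Marcovici~\cite{BFMM} formulated the problem for infinite graphs, and in particular for Cayley graphs of groups. The initial bits are independent and equal to $1$ with probability $p$. A rule \emph{classifies the density} if, for every $p\neq1/2$, the probability that any given node holds the more likely initial bit tends to $1$. They found such rules on $\Z^d$, $d\geq2$, and on regular trees of degree at least three, and noted that a solution on a subgroup gives a solution on the group. Their proofs use planar percolation in the first case and the independence of disjoint branches in the second. Neither argument applies to the line, to irregular graphs, or to infinite torsion groups, which do not even contain a copy of $\Z$. This leaves the question: \emph{On which infinite graphs can the density be classified?} We show that it can be classified on every connected one of bounded degree.

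Our rule is a probabilistic cellular automaton that depends only on the degree bound. It needs no symmetry, growth or expansion assumption. Its probability of error decays polynomially in time, uniformly over the graph and the node. The time needed to reach a given accuracy is polynomial in the inverse of the \emph{voting margin} $|2p-1|$.

The rule simulates tokens that walk at random, each carrying one initial vote. Opposite votes cancel when they meet, and tokens paint the nodes that they pass. The difficulty is that the tokens are written in the same bits that must become constant, so their density has to tend to zero without the majority being lost. We remove tokens without regard to their votes, and only when many of them come together. This is slow enough that pairwise meetings remain frequent on every infinite graph.

\paragraph{Cayley graph example} On a Cayley graph, our rule is a probabilistic cellular automaton in the usual, translation invariant sense. We deduce that the density can be classified on a countable group if and only if the group has an infinite finitely generated subgroup. For instance, it can be classified on Grigorchuk's group and on the infinite free Burnside groups.

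\paragraph{Outline of the Paper} Section~\ref{sec:rel} reviews earlier work, and Section~\ref{sec:alg} defines the rule. Section~\ref{sec:gen} contains the main result, Theorem~\ref{thm:main}. Section~\ref{sec:app} applies it to groups and compares it with a lower bound on the line. Section~\ref{sec:conc} lists open questions. The estimates that concern only the numbers of tokens are proved in the appendix.

\section{Related Work}\label{sec:rel}

Density classification was first studied on finite rings. Land and Belew~\cite{LB} proved that no two-state cellular automaton classifies every configuration on every ring, and this was extended to random rules in~\cite{BFMM}. Fat\`es~\cite{Fates} gave random rules whose error on a given ring can be made arbitrarily small by tuning a parameter.

On infinite lattices, the question appears in the work of Cox and Durrett~\cite{CD} under the name of bifurcation. Several natural rules are known to succeed when $p$ is close to $0$ or $1$. Examples are zero-temperature Glauber dynamics on $\Z^d$, $d\geq2$~\cite{FSS}, and the G\'acs--Kurdyumov--Levin and modified traffic rules on $\Z$~\cite{Taati}. The closest work to ours is~\cite{BFMM}, which treats all $p\neq1/2$ and covers every group that contains $\Z^2$ or a non-abelian free group. The case of $\Z$ is left open in~\cite{BFMM,Taati}. The automata of~\cite{BFMM} are deterministic and have small neighbourhoods. Ours is random and has a very large neighbourhood, but it works on every graph.

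On finite graphs, the majority can be computed exactly if extra states are allowed. B\'en\'ezit, Thiran and Vetterli~\cite{BTV} gave a protocol with a strong and a weak state for each opinion, and our tokens vote by a version of their rules. Draief and Vojnovi\'c~\cite{DV} bounded its convergence time; see~\cite{RSSV} for more recent results. We take two techniques from~\cite{DV}. One is to treat the depletion of the strong and of the weak minority as separate phases. The other is to view a minority vote as a random walk that is killed by a moving set of majority votes. Their eigenvalue bound needs a finite graph, and we use a second moment estimate in its place. The four-state protocol does not itself classify the density, since strong and weak states both persist in the limit.

Hellouin de Menibus and Sablik~\cite{HS} obtain prescribed limit measures on $\Z$ by running computations on a set of cells of vanishing density. They also encode auxiliary states by words that the limit measure does not charge. We use the same general idea, but their construction depends on the linear order of $\Z$.

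Finally, our tokens are related to annihilating and coalescing random walks. Controlling a two-type annihilating system through the fluctuations of its signed particle count goes back to Bramson and Lebowitz~\cite{BL}; see~\cite{CRS} for other transitive graphs. Van den Berg and Kesten~\cite{BK} studied walks on $\Z^d$ whose removal depends on the occupancy of a site. One step in Appendix~\ref{app:lower} adapts the duality argument that gives a lower bound of order $1/t$ for the density of coalescing walks on graphs of bounded degree~\cite{BFGJK}.

\section{Algorithm and Notation}\label{sec:alg}

We define the rule in two layers: a process of tokens, and a way of storing that process in bits.

\paragraph{Networks and local rules} Fix $\Delta\geq2$. A \emph{network} is a connected simple graph $G=(V,E)$ in which every node labels its incident edges with distinct \emph{ports} from $\{1,\dots,\Delta\}$. The labelling is arbitrary, and isomorphisms are required to preserve it. An automorphism that fixes a node fixes its neighbours, and is therefore the identity. Throughout, $G$ is infinite, and $B(x,r)$ is the ball of radius $r$ around $x$.

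A \emph{local rule} of radius $r$ defines a Markov chain $(X_t)_{t\geq0}$ on $\{0,1\}^V$. Given $X_t$, the states $X_{t+1}(v)$ are independent. The law of $X_{t+1}(v)$ depends only on the isomorphism class of $B(v,r)$, rooted at $v$ and marked by $X_t$. The states $X_0(v)$ are independent and equal to $1$ with probability $p$. The \emph{majority state} $b$ is $1$ if $p>1/2$ and $0$ if $p<1/2$.

\paragraph{Parameters} Let
$$
K=300,\qquad \kappa=\frac1{8K},\qquad M=24K^2,
$$
so that $\kappa M=3K$. Let $\Omega$ be the set of pairs consisting of an ordering of $\{1,\dots,K\}$ and an element of $\{1,\dots,2\Delta\}^K$. Put
$$
m=3K+|\Omega|-2,\quad L=1+Mm(M+2),\quad D=M(2L+3),\quad R=L+M+1.
$$

\paragraph{Token update rules} Each node holds a list of at most $K$ tokens. A token has a \emph{colour}, $0$ or $1$, and is either \emph{strong} or \emph{weak}. Its \emph{charge} is $+1$ if it is a strong $1$, is $-1$ if it is a strong $0$, and is $0$ if it is weak. A \emph{round} consists of four operations, each performed at all nodes simultaneously.
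\begin{enumerate}
\item \emph{Move.} The list is shuffled uniformly. Each token then draws a uniform number in $\{1,\dots,2\Delta\}$. It crosses the edge with that port if there is one, and otherwise stays.
\item \emph{Cap.} The tokens now at the node are listed, first those that stayed and then by port of arrival, with ties broken by the shuffled order. All but the first $K$ are removed.
\item \emph{Thin.} A node $x$ is \emph{crowded} if $B(x,D)$ holds more than $M$ tokens. All tokens at crowded nodes are removed.
\item \emph{Vote.} Let $q$ be the total charge at the node. If $q=0$, all its tokens become weak and keep their colours. Otherwise they all take colour $1$ if $q>0$ and colour $0$ if $q<0$. The first $|q|$ tokens that were already strong with that colour stay strong, and all others are weak.
\end{enumerate}
One uniform element of $\Omega$ supplies all the randomness that a node needs in a round.

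\paragraph{Example} Suppose that, before a vote, a node holds two strong $1$s, a strong $0$ and a weak $0$. Then $q=1$. After the vote all four tokens have colour $1$, and one is strong. The strong $0$ has cancelled against a strong $1$, and both remain as weak tokens. In general, a vote preserves the total charge at a node, and the motion and removal of tokens never depend on colours or strengths.

\paragraph{Storing tokens in bits} Divide a set $S\subset V$ into \emph{clusters}, the connected components obtained by linking nodes of $S$ at distance at most $2L+3$. A cluster is \emph{small} if it has at most $M$ nodes. Every node of a cluster that is not small has more than $M$ nodes of $S$ within distance $D$. Hence, after Thin, all clusters of occupied nodes are small.

Let $U$ be a small cluster. Its $k$th \emph{shell} is the set of nodes at distance exactly $k$ from $U$. Let $W(U)$ be the union of the shells $0,\dots,L+1$. The set $W(U)$ is connected, and distinct clusters have disjoint sets $W(U)$.

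The \emph{view} of $x\in U$ is the isomorphism class of the network induced on $W(U)$, with $U$ marked and $x$ as root. There are finitely many possible views, and we fix an order on them. For each view we also fix a path $\gamma(1),\dots,\gamma(L)$ with $\gamma(k)$ in shell $k$. Such a path exists because $G$ is infinite and connected. A rooted network has no nontrivial automorphism, so this determines a path $\gamma_x$ for every $x\in U$.

Let $r(x)\in\{0,\dots,M-1\}$ be the number of distinct views of nodes of $U$ that precede the view of $x$. The \emph{register} of $x$ is the sequence of $m$ nodes
$$
\gamma_x\bigl(1+j(M+2)\bigr),\qquad r(x)m<j\leq(r(x)+1)m.
$$
Distinct nodes $x,x'\in U$ have disjoint registers. If their views differ, their registers lie in different shells. If their views agree, an automorphism of $W(U)$ maps $x$ to $x'$ and $\gamma_x$ to $\gamma_{x'}$. It has no fixed point, so $\gamma_x(k)\neq\gamma_{x'}(k)$ for every $k$.

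The \emph{tape} of $U$ is the set $\{\gamma_x(k):x\in U,\ 2\leq k\leq L\}$. A configuration \emph{displays} $U$ if it equals $1$ on $U$, equals $1$ on the tape outside the registers, and equals $0$ on the part of $W(U)$ outside $U$ and the tape. The registers may contain anything.

The register of $x$ describes the list of tokens at $x$. The length of the list is one plus the number of ones among the first $K-1$ bits. The next $2K$ bits give a colour and a strength for each position in the list, with $1$ meaning strong; unused positions are written as zeros. The last $|\Omega|-1$ bits are \emph{coins}. Identifying $\Omega$ with $\{1,\dots,|\Omega|\}$, they encode the position of their first $1$, or $|\Omega|$ if there is none. \emph{Fresh} coins are independent, the $i$th being $1$ with probability $1/(|\Omega|-i+1)$. They encode a uniform element of $\Omega$.

\paragraph{State update rules} A \emph{speck} is a node in state $1$ whose connected component of nodes in state $1$ has at most $M$ nodes. One step of our rule is the composition of the following operations.
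\begin{enumerate}
\item \emph{Read.} Divide the specks into clusters. For every small cluster that is displayed, read the tokens at its nodes from their registers. These are the \emph{old} tokens. Perform one round, using the coins in the registers, to obtain the \emph{new} tokens.
\item \emph{Paint.} Every node within distance $R$ of an old token takes the smallest colour of the old tokens within distance $R$ of it.
\item \emph{Clear.} For every cluster $U$ of the nodes that hold new tokens, set $W(U)$ to $0$.
\item \emph{Erase.} Set all specks of the resulting configuration to $0$.
\item \emph{Write.} Display each cluster $U$ from operation 3, with the new lists and fresh coins in its registers.
\end{enumerate}
Being a speck can be decided within distance $M$, and belonging to a small cluster within a further distance $D$. Thus each operation has bounded range. The only random outputs are the fresh coins, and these are independent. We have therefore defined a local rule whose radius depends only on $\Delta$. The two constant configurations have no specks and are fixed points, which settles the cases $p=0$ and $p=1$.

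\paragraph{Additional notation} In a \emph{token process}, round $0$ consists of Vote alone, and rounds $1,2,\dots$ consist of all four operations. ``At time $t$'' means at the end of round $t$. We write $\eta_t(x)$ for the number of tokens at $x$ at time $t$, and we name each token by its node and list position at time $0$. We fix $\theta\in(0,1/2)$ and assume that $p\in[\theta,1-\theta]$. The letters $C$ and $c$ denote positive constants that depend only on $\Delta$ and $\theta$, unless stated otherwise.

Let $P$ be the transition matrix of one move. It is symmetric, equals $1/(2\Delta)$ on edges, and is at least $1/2$ on the diagonal. It satisfies the standard bound
\begin{equation}\label{eq:heat}
P^t(x,y)\leq C(t+1)^{-1/2},
\end{equation}
whose proof is recalled in Appendix~\ref{app:heat}.

The moves of distinct tokens are independent. We may therefore attach to each token an independent infinite $P$-walk, which it follows until it is removed. Suppose that such walks start with at most $K$ at each node. By the symmetry of $P$, the expected number at any node at any later time is at most $K$. Hence, for any deterministic sequence of nodes $(y_s)$ and any interval $I$ of $\tau$ later times,
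\begin{equation}\label{eq:square}
\sum_w\E\Bigl[\#\{s\in I:\text{walk $w$ is at $y_s$ at time $s$}\}^2\Bigr]
\leq2K\sum_{\substack{s,s'\in I\\ s\leq s'}}P^{s'-s}(y_s,y_{s'})\leq C\tau^{3/2}.
\end{equation}

\section{General Bound for the Probability of Error}\label{sec:gen}

We state four lemmas and then the main result. The first lemma says that the rule runs a token process whose initial votes are fair samples of the input.

\begin{lemma}\label{lem:sim}
There is a token process such that, for every $t\geq0$, the tokens read from $X_{t+1}$ are its tokens at time $t$. The random choices in its rounds $1,2,\dots$ are independent of $X_0$. Moreover:
\begin{enumerate}
\item[(a)] $\eta_0(x)$ is a function of the restriction of $X_0$ to $B(x,C)$;
\item[(b)] for each $r$, the probability that $x$ holds the only token in $B(x,r)$ at time $0$ is at least a positive constant that depends only on $r$, $\Delta$ and $\theta$;
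\item[(c)] given $\eta_0$, the charges before the vote of round $0$ are independent and identically distributed, with mean $\mu=p(2p-1)$.
\end{enumerate}
\end{lemma}

The second lemma says that tokens become sparse. We state it for a general way of removing them, since it will be applied to several processes.

\begin{lemma}\label{lem:sparse}
Let tokens follow independent $P$-walks from a fixed initial configuration. Suppose that the removals up to any time depend only on the walks up to that time and on randomness independent of the walks. Suppose also that every node holds at most $K$ tokens at every time. Then, for all $x$, $r$, $k$ and $s\geq1$,
$$
\P\bigl(B(x,r)\text{ holds at least $k$ tokens at time }s\bigr)\leq Cs^{-\kappa k},
$$
where $C$ depends only on $\Delta$, $r$ and $k$.
\end{lemma}

In the next two lemmas, $1\leq\tau\leq t/2$ and $I=\{t-\tau+1,\dots,t\}$. For a token $o$ that is present at time $t$ and has trajectory $(Y_s)$, let
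$$
N_o=\sum_{s\in I}\bigl(\eta_s(Y_s)-1\bigr)
$$
be the number of its encounters with other tokens during $I$.

\begin{lemma}\label{lem:meet}
There is a constant $c_0>0$ such that, with $\nu=c_0\tau t^{-4/K}$, each of the following is at most $C\tau^{-1/2}t^{8/K}$ for every node $x$:
\begin{enumerate}
\item[(a)] the expected number of tokens $o$ at $x$ at time $t$ with $N_o<\nu$;
\item[(b)] the probability that $x$ holds no token at any time in $I$.
\end{enumerate}
\end{lemma}

Call a token present at time $t$ \emph{uninformed} if, for every $s\in I$, the other tokens at its node have total charge at most $0$ just before the vote of round $s$.

\begin{lemma}\label{lem:charge}
If $\mu>0$, the expected number of uninformed tokens at any node at time $t$ is at most $C\mu^{-2}\tau^{-1/2}t^{8/K}$.
\end{lemma}

\begin{theorem}\label{thm:main}
For every $\Delta\geq2$, the rule of Section~\ref{sec:alg} classifies the density on every infinite network with degrees at most $\Delta$. For each $\theta\in(0,1/2)$ there is a constant $C=C(\Delta,\theta)$ such that, on every such network,
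$$
\P\bigl(X_t(v)\neq b\bigr)\leq\frac{C}{(2p-1)^2}\,t^{-\kappa},\qquad\kappa=\frac1{2400},
$$
for all nodes $v$, all $t\geq1$, and all $p\in[\theta,1-\theta]$ with $p\neq1/2$.
\end{theorem}

The proof applies Lemma~\ref{lem:charge} twice. With a long interval $I$, it shows that strong minority tokens are rare. With a shorter interval, it shows that all minority tokens are rare. We then choose a still shorter interval, during which $v$ is likely to be visited by a token but unlikely to be approached by a minority token. The painting done in that interval leaves $v$ in the majority state.

\paragraph{Tightness of the bound} We have not optimized the exponent or the radius of the rule. A polynomial dependence of the time on the voting margin cannot be avoided; see Proposition~\ref{pro:line}. The convergence in the theorem is in probability, which is what the definition in~\cite{BFMM} requires. We do not claim that each node is almost surely constant from some time on.

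Lemmas~\ref{lem:sparse} and~\ref{lem:meet} are proved in the appendix. The remaining proofs follow.

\subsection{Proof of Lemma~\ref{lem:sim}}

Suppose that a configuration displays a small cluster $U$. Shell $1$ is in state $0$, so all nodes of $U$ are specks. Every node of the tape lies on, or is adjacent to, a stretch of $M+1$ consecutive nodes of some $\gamma_x$ that lies in the tape and avoids the shells $1+j(M+2)$. Such a stretch is in state $1$, so no node of the tape is a speck. Finally, shell $L+1$ is in state $0$. Two conclusions follow: the specks in $W(U)$ are exactly the nodes of $U$, and changing the registers of $U$ does not change the set of specks anywhere in $G$.

Erase removes whole components, so it leaves no specks. Write then changes only the shells $0,\dots,L$ of the cleared regions, which does not affect the components outside those regions. Hence, after any step, the specks are exactly the nodes that hold new tokens. Their clusters are small and displayed, so the next step reads precisely these tokens.

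All steps after the first use fresh coins, and so perform correctly distributed rounds. The first step uses the coins that it finds in $X_0$. We take the outcome of its Move, Cap and Thin as the initial condition, and its Vote as round $0$. This defines the token process. Part (a) holds because the operations have bounded range.

For (b), prescribe $X_0$ on $B(x,r+D+2L+4)$ as follows. It displays $\{x\}$, with one token and with coins that keep this token in place, and it is $0$ on the rest of the ball. Then $x$ holds the only token in $B(x,r)$ at time $0$. This event fixes a bounded number of bits, and each has probability at least $\theta$.

For (c), changing the registers of a displayed cluster of specks changes neither the specks nor which of their clusters are displayed, because the sets $W(U)$ are disjoint. Condition on the family of displayed small clusters of specks in $X_0$, and on all bits of $X_0$ except the colour and strength bits in their registers. The latter bits then remain independent and equal to $1$ with probability $p$. The conditioning determines the first Move, Cap and Thin. The surviving tokens therefore have independent charges, with mean $p^2-p(1-p)=\mu$. \qed

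\subsection{Proof of Lemma~\ref{lem:charge}}

Fix a node $x$ and a token $o$. Let $E_o$ be the event that $o$ is present at $x$ at time $t$; we work on this event. For $w\neq o$, let $\ell_w$ be the number of times $s\in I$ at which $w$ is present at the node of $o$. Let $\ell_w^{>r}$ count only those times with $s>r$. Then $N_o=\sum_{w\neq o}\ell_w$. Since tokens move at most one edge per round, only finitely many tokens contribute to the sums below.

Let $Z_o$ be the sum, over $s\in I$, of the total charge of the other tokens at the node of $o$ just before the vote of round $s$. If $o$ is uninformed, then $Z_o\leq0$. We compare $Z_o$ with $\mu N_o$.

In each vote, equally many strong $1$s and strong $0$s become weak at a node. Pair them in list order. A weak token never becomes strong, so each token belongs to at most one pair. Let $\xi_w$ be the initial charge of $w$. If $w$ is paired in round $r$, it contributes $\xi_w(\ell_w-\ell_w^{>r})$ to $Z_o$. If it is never paired, it contributes $\xi_w\ell_w$. Thus
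\begin{equation}\label{eq:decomp}
Z_o-\mu N_o=\sum_{w\neq o}(\xi_w-\mu)\ell_w-\sum_{w,w'\neq o}\ \sum_{r<t}F_{w,w',r}-e,
\end{equation}
where
$$
F_{w,w',r}=\one\{\xi_w=1\text{ and $w$ is paired with $w'$ in round }r\}\,\bigl(\ell_w^{>r}-\ell_{w'}^{>r}\bigr).
$$
The term $e$ comes from the partner of $o$, if there is one, and satisfies $|e|\leq\max_w\ell_w$.

Put $\Sigma_o=\E[\one_{E_o}\sum_{w\neq o}\ell_w^2]$. We claim that each of the three terms on the right of \eqref{eq:decomp}, multiplied by $\one_{E_o}$, has second moment at most $\Sigma_o$. For $e$ this is immediate. For the first term it follows from Lemma~\ref{lem:sim}(c): given all trajectories and removals, the $\xi_w$ are independent, with mean $\mu$ and variance at most $1$.

For the second term, fix $(w,w',r)$. On the event in the definition of $F_{w,w',r}$, exchange $w$ and $w'$ in the outcome of the shuffle at their common node in round $r+1$. This event is determined before that shuffle, and the shuffle is uniform, so the exchange preserves the probability measure. It swaps the futures of $w$ and $w'$. Both are weak, so it changes no charge, no pairing, and no trajectory of another token. It therefore reverses the sign of $F_{w,w',r}$ and preserves $E_o$ and all the other terms $F$. The variables $\one_{E_o}F_{w,w',r}$ are thus orthogonal. Since the pairs are disjoint, $\sum F_{w,w',r}^2\leq\sum_w\ell_w^2$. The claim follows.

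Given $\eta_0$ and the walk of $o$, inequality \eqref{eq:square} applies to the walks of the other tokens. Also, the expected number of walks at $x$ at time $t$ is at most $K$. Hence
$$
\sum_o\E\bigl[\one_{E_o}(Z_o-\mu N_o)^2\bigr]\leq9\sum_o\Sigma_o\leq C\tau^{3/2}.
$$
An uninformed token with $N_o\geq\nu$ has $(Z_o-\mu N_o)^2\geq\mu^2\nu^2$. The expected number of such tokens at $x$ is therefore at most
$$
\frac{C\tau^{3/2}}{\mu^2\nu^2}\leq C\mu^{-2}\tau^{-1/2}t^{8/K}.
$$
Lemma~\ref{lem:meet}(a) accounts for the tokens with $N_o<\nu$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $t$ is large. The token update rules are symmetric in the two colours. In the two phases below we therefore suppose that $\mu>0$; for $\mu<0$ the same bounds hold with the colours exchanged.

\paragraph{Phase 1: Depletion of strong minority tokens} A token that is a strong $0$ at time $t$ has been a strong $0$ throughout. At every vote, the total charge at its node was then at most $-1$, so the other tokens there had total charge at most $0$. The token is thus uninformed. Lemma~\ref{lem:charge} with $\tau=\lfloor t/2\rfloor$ gives
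\begin{equation}\label{eq:phase1}
\E\,\#\{\text{strong $0$s at $x$ at time }t\}\leq C\mu^{-2}t^{-1/2+8/K}.
\end{equation}

\paragraph{Phase 2: Depletion of weak minority tokens} Take $\tau=\lceil t^{1/3}\rceil$. Call a token \emph{exposed} if, for some $s\in I$, its node contains a strong $0$ just before the vote of round $s$.

A token of colour $0$ at time $t$ is exposed or uninformed. Indeed, if it is neither, then the total charge at its node is nonnegative at every vote in $I$ and positive at one of them. It takes colour $1$ at that vote and keeps it.

A strong $0$ at $y$ before the vote of round $s$ was a strong $0$ in $B(y,1)$ at time $s-1\geq t/2$. At most $K$ tokens are at $y$ at time $s$, and each is at $x$ at time $t$ with conditional probability at most $P^{t-s}(y,x)$. By \eqref{eq:phase1}, the expected number of exposed tokens at $x$ at time $t$ is at most
$$
\sum_{s\in I}\sum_yC\mu^{-2}t^{-1/2+8/K}P^{t-s}(y,x)=C\mu^{-2}\tau t^{-1/2+8/K}.
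$$
Adding the bound of Lemma~\ref{lem:charge}, we obtain, for either sign of $\mu$,
\begin{equation}\label{eq:phase2}
\E\,\#\{\text{tokens of colour $1-b$ at $x$ at time }t\}\leq C\mu^{-2}t^{-1/6+8/K}.
\end{equation}

\paragraph{The state of a node} Now take $\tau=\lceil t^{1/9}\rceil$, and consider three events:
\begin{enumerate}
\item[(i)] $v$ holds a token at some time in $I$;
\item[(ii)] $B(v,R+M)$ holds no token of colour $1-b$ at any time in $I$;
\item[(iii)] $B(v,R)$ holds no token at time $t$.
\end{enumerate}
We show that together they imply $X_{t+1}(v)=b$.

Let $s$ be the last time in $I$ at which some $z\in B(v,R)$ holds a token. It exists by (i), and $s<t$ by (iii). The ball $B(z,R)$ is connected and has more than $M$ nodes. It therefore contains a connected set $S$ of $M+1$ nodes with $v\in S$. Note that $S\subset B(v,M)$.

For $s\leq r<t$, consider the step from $X_{r+1}$ to $X_{r+2}$. Its old tokens are those at time $r$, and its new tokens are those at time $r+1$. No new token is within distance $R=L+M+1$ of $v$, so Clear and Write do not touch $S$. By (ii), Paint can write only $b$ on $S$. For $r=s$, it writes $b$ on all of $S$. Erase does not undo this: if $b=0$ it cannot, and if $b=1$ then $S$ lies in a component of more than $M$ nodes. Hence $X_{t+1}(v)=b$.

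By Lemma~\ref{lem:meet}(b), inequality \eqref{eq:phase2} and Lemma~\ref{lem:sparse}, respectively, the probabilities that (i), (ii) and (iii) fail sum to at most
$$
Ct^{-1/18+8/K}+C\mu^{-2}t^{1/9-1/6+8/K}+Ct^{-\kappa}.
$$
Since $1/18-8/K>\kappa$ and $|\mu|\geq\theta|2p-1|$, the theorem follows. \qed

\section{Application to Particular Graphs}\label{sec:app}

\subsection{Cayley Graphs}

Let $\Gamma$ be a countable group. Following~\cite{BFMM}, a rule on $\{0,1\}^\Gamma$ has a finite neighbourhood $\mathcal N\subset\Gamma$. It resamples the state at $g$ from a law that depends on the states at $gh$, $h\in\mathcal N$, in the same way for every $g$. It is a \emph{probabilistic cellular automaton} if all sites are updated simultaneously and independently. It is an \emph{interacting particle system} if sites are updated at the times of independent Poisson clocks. The group is \emph{locally finite} if all its finitely generated subgroups are finite.

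\begin{corollary}\label{cor:groups}
If $\Gamma$ is not locally finite, then some probabilistic cellular automaton classifies the density on $\Gamma$. If $\Gamma$ is locally finite, then no probabilistic cellular automaton or interacting particle system does.
\end{corollary}

\begin{proof}
Let $H\leq\Gamma$ be infinite, with a finite symmetric generating set that does not contain the identity. In its Cayley graph, give the edge from $g$ to $gh$ the port $h$ at $g$. Left translations preserve the ports, so our rule is a probabilistic cellular automaton on $H$. It classifies the density by Theorem~\ref{thm:main}. As observed in~\cite{BFMM}, running it on every left coset of $H$ classifies the density on $\Gamma$.

If $\Gamma$ is locally finite, then $\mathcal N$ generates a finite subgroup $H$, and the states on $H$ evolve autonomously. Comparing the laws of the initial states on $H$ gives, for $g\in H$,
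$$
\P_{p=2/3}(X_t(g)=1)\leq2^{|H|}\,\P_{p=1/3}(X_t(g)=1).
$$
The left side cannot tend to $1$ while the right side tends to $0$.
\end{proof}

\subsection{The Line}

Let the voting margin be $\varepsilon\in(0,1/2]$, so that $p=(1\pm\varepsilon)/2$. By Theorem~\ref{thm:main}, on every infinite network, each node is correct with probability at least $3/4$ at all times $t\geq C\varepsilon^{-2/\kappa}$. The usual sampling bound shows that, on the line, only the exponent can be improved.

\begin{proposition}\label{pro:line}
If a local rule of radius $r$ on $\Z$ satisfies $\P(X_t(0)=b)\geq3/4$ for both values $p=(1\pm\varepsilon)/2$, then $2rt+1\geq1/(8\varepsilon^2)$.
\end{proposition}

\begin{proof}
The state $X_t(0)$ depends on $2rt+1$ initial bits and on independent randomness. The two laws of these bits must therefore be at total variation distance at least $1/2$. Their relative entropy is $(2rt+1)\varepsilon\log\frac{1+\varepsilon}{1-\varepsilon}\leq4(2rt+1)\varepsilon^2$. By Pinsker's inequality, it is at least twice the square of the total variation distance.
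\end{proof}

\section{Conclusion}\label{sec:conc}

We showed that one two-state local rule classifies the density on all infinite networks with a given degree bound, with a probability of error that decays polynomially and uniformly. For countable groups, local finiteness is the only obstruction to classifying the density.

Our rule uses random choices, simultaneous updates and port numbers. It would be interesting to know which of these can be dropped on general graphs. In particular, we do not know whether every infinite finitely generated torsion group admits a deterministic classifier, or a classifier under which each node almost surely fixates.

\appendix
\section{Estimates for the Numbers of Tokens}

\subsection{Proof of Inequality \eqref{eq:heat}}\label{app:heat}

Let $f=P^t(x,\cdot)$, $u_t=\|f\|_2^2$ and $a=\|f\|_\infty\geq u_t$. Fewer than $2/a$ nodes have $f>a/2$. Along an infinite self-avoiding path from a maximizer, $f$ therefore drops by $a/2$ within $2/a$ steps. By the Cauchy--Schwarz inequality, $\sum_{\{y,z\}\in E}(f(y)-f(z))^2\geq a^3/8$. The spectrum of $P$ lies in $[0,1]$, so
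$$
u_t-u_{t+1}=\langle f,(\mathrm{Id}-P^2)f\rangle\geq\langle f,(\mathrm{Id}-P)f\rangle\geq\frac{u_t^3}{16\Delta}.
$$
This gives $u_{t+1}^{-2}-u_t^{-2}\geq1/(8\Delta)$, and hence $u_t\leq C(t+1)^{-1/2}$ for every $x$. By the Cauchy--Schwarz inequality, the same bound holds for $P^{2t}(x,y)$, and therefore for $P^{2t+1}(x,y)$. \qed

\subsection{Proof of Lemma~\ref{lem:sparse}}

We may assume that $s$ is large. Put
$$
\rho=s^{-\kappa},\qquad u=\lfloor\sqrt{s/2}\rfloor,\qquad Q=P^u,\qquad\beta=\frac1K\Bigl(\frac{\rho}{4K+4}\Bigr)^{K+1}\geq cs^{-1/4}.
$$
By \eqref{eq:heat}, every entry of $Q$ is at most $Cs^{-1/4}\leq\rho/(2K+2)$. Let $\zeta_j$ be the vector of token counts at time $ju$.

Condition on the history up to time $ju$. Let $J(y)$ be the number of tokens present at that time whose walks are at $y$ at time $(j+1)u$. Then $\zeta_{j+1}(y)\leq\min\{K,J(y)\}$. The variable $J(y)$ is a sum of independent indicators, with mean $H(y)=(Q\zeta_j)(y)\leq K$.

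If $H(y)\geq\rho$, we can greedily form $K+1$ disjoint groups of these indicators, each with total mean between $\rho/(2K+2)$ and $\rho/(K+1)$. Each group contains a success with probability at least $\rho/(4K+4)$. Thus $\P(J(y)>K)\geq K\beta\geq\beta H(y)$. Whether or not $H(y)\geq\rho$, it follows that
\begin{equation}\label{eq:tangent}
\E\min\{K,J(y)\}\leq H(y)-\P(J(y)>K)\leq(1-\beta)H(y)+\beta\rho.
\end{equation}

When balls are thrown independently into bins, with arbitrary distributions, the bin counts are negatively associated~\cite{DR}. In particular, $\E\prod_yg_y(J(y))\leq\prod_y\E g_y(J(y))$ for any finite family of nonnegative nondecreasing functions $g_y$.

Let $f$ have finite support, with $0\leq f\leq\beta/(2K)$. For $0\leq a\leq\beta/2$ we have $e^a\leq1+(1+\beta/2)a$. Combining this with negative association and \eqref{eq:tangent} gives
$$
\E\bigl[e^{\langle f,\zeta_{j+1}\rangle}\mid\text{history up to }ju\bigr]
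\leq\exp\Bigl(2\beta\rho\|f\|_1+\bigl\langle(1-\beta/2)Qf,\zeta_j\bigr\rangle\Bigr).
$$
The function $(1-\beta/2)Qf$ satisfies the same conditions as $f$, and its $\ell^1$ norm is $(1-\beta/2)\|f\|_1$. Iterating $u$ times, and using $u\beta\geq cs^{1/4}$, we get
\begin{equation}\label{eq:expmom}
\E e^{\langle f,\zeta_u\rangle}\leq\exp\Bigl(\|f\|_1\bigl(4\rho+K(1-\beta/2)^u\bigr)\Bigr)\leq e^{5\rho\|f\|_1}.
\end{equation}

Let $B=B(x,r)$, let $N$ be the number of tokens in $B$ at time $s$, and take $f(y)=P^{s-u^2}(y,B)/\rho$. Since $s-u^2\geq s/2$, we have $f\leq C|B|s^{-1/2+\kappa}\leq\beta/(2K)$. Also $\|f\|_1=|B|/\rho$. The walks are independent after time $u^2$, so \eqref{eq:expmom} yields
$$
\E(1+1/\rho)^N\leq\E\prod_y(1+f(y))^{\zeta_u(y)}\leq e^{5|B|}.
$$
By Markov's inequality, $\P(N\geq k)\leq e^{5|B|}\rho^k$. \qed

\subsection{A Lower Bound on the Density}\label{app:lower}

Thin may remove a positive fraction of the tokens in the first few rounds. The next lemma shows that enough tokens survive in every widely spread average.

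\begin{lemma}\label{lem:lower}
There is a constant $c_1>0$ such that, for every $T\geq1$ and every finitely supported probability vector $h$ on $V$,
$$
\P\bigl(\langle h,\eta_T\rangle<c_1/T\bigr)\leq CT^5\|h\|_\infty.
$$
\end{lemma}

\begin{proof}
For $s\geq1$, $y\in V$ and $i\leq K$, let the \emph{arrow} $A_s(y,i)$ be the destination, in round $s$, of position $i$ in the shuffled list at $y$. We may define the arrows for all positions, occupied or not, so that they are independent with laws $P(y,\cdot)$ and independent of $X_0$. For $\zeta\in\{0,\dots,K\}^V$, put
$$
\Phi_s(\zeta)(z)=\min\bigl\{K,\ \#\{(y,i):i\leq\zeta(y),\ A_s(y,i)=z\}\bigr\}.
$$
Then $\eta_s$ is obtained from $\Phi_s(\eta_{s-1})$ by emptying its crowded nodes.

Define two more processes, with $\eta^+_0=\eta^-_0=\eta_0$. Let $\eta^+_s=\Phi_s(\eta^+_{s-1})$. Obtain $\eta^-_s$ from $\Phi_s(\eta^-_{s-1})$ by emptying the nodes that are crowded in $\eta^+_s$. The maps $\Phi_s$ are monotone, so $\eta^-_s\leq\eta_s\leq\eta^+_s$ by induction. We bound the mean and the variance of $\langle h,\eta^-_T\rangle$.

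\emph{The mean.} Let $g_z$ be the path from $z$ along first arrows: $g_z(0)=z$ and $g_z(s)=A_s(g_z(s-1),1)$. If $\eta_0(z)\geq1$, we can realize $\eta^+$ by tokens, one of which starts at $z$, always uses the first arrow, and is never removed. Distinct tokens use distinct arrows, so they follow independent walks. Apply Lemma~\ref{lem:sparse} to the other tokens, given $\eta_0$ and $g_z$. This yields
$$
\P\bigl(g_z(s)\text{ is crowded in }\eta^+_s\mid\eta_0,g_z\bigr)\leq Cs^{-\kappa M}=Cs^{-3K}.
$$
Choose a constant $s_0$ such that these bounds sum to at most $1/2$ over $s>s_0$. Call $z$ \emph{lonely} if it holds the only token in $B(z,D+2s_0)$ at time $0$. If $z$ is lonely, then $g_z(s)$ is not crowded for any $s\leq s_0$.

Fix $y$. Let $\Lambda$ count the lonely nodes $z$ such that $g_z(T)=y$ and $g_z(s)$ is not crowded in $\eta^+_s$ for any $1\leq s\leq T$. If $\Lambda>0$, then $\eta^-_T(y)\geq1$. By Lemma~\ref{lem:sim}(b),
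$$
\E\Lambda\geq\frac12\sum_z\P(z\text{ is lonely})P^T(z,y)\geq c.
$$
Let $\Lambda_j$ be the number of nodes from which the first arrows, followed from time $T-j$, lead to $y$ at time $T$. Then $\Lambda_0=1$ and $\Lambda\leq\Lambda_T$. Given the arrows of the last $j$ rounds, $\Lambda_{j+1}$ is a sum of independent indicators with mean $\Lambda_j$, because $P$ is symmetric. Hence $\E\Lambda_j=1$ and $\E\Lambda_{j+1}^2\leq\E\Lambda_j^2+1$. Therefore
$$
\E\eta^-_T(y)\geq\P(\Lambda>0)\geq\frac{(\E\Lambda)^2}{\E\Lambda^2}\geq\frac{c^2}{T+1}\geq\frac{2c_1}T
$$
for a suitable $c_1>0$.

\emph{The variance.} The variable $\langle h,\eta^-_T\rangle$ is a function of finitely many independent inputs, namely bits of $X_0$ and arrows. Let $\eta^{\pm,a}$ denote the processes obtained by independently resampling the input $a$. The Efron--Stein inequality~\cite[Theorem 3.1]{BLM} states that
\begin{equation}\label{eq:ES}
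\operatorname{Var}\langle h,\eta^-_T\rangle\leq\frac12\sum_a\E\langle h,\eta^-_T-\eta^{-,a}_T\rangle^2.
\end{equation}
For any $\zeta$ and $\zeta'$,
\begin{equation}\label{eq:contract}
|\Phi_s(\zeta)(z)-\Phi_s(\zeta')(z)|\leq\#\{(y,i):(\zeta\wedge\zeta')(y)<i\leq(\zeta\vee\zeta')(y),\ A_s(y,i)=z\}.
\end{equation}
In particular, $\Phi_s$ does not increase $\ell^1$ distances. Resampling one arrow changes $\Phi_s(\zeta)$ by at most $2$ in $\ell^1$. Resampling one bit changes $\eta_0$ by at most $C$, by Lemma~\ref{lem:sim}(a). Thus $\|\eta^+_s-\eta^{+,a}_s\|_1\leq C$ for all $s$, and the two sets of crowded nodes differ in at most $C$ nodes at each time. It follows that $\|\eta^-_T-\eta^{-,a}_T\|_1\leq CT$, and so
\begin{equation}\label{eq:pathwise}
|\langle h,\eta^-_T-\eta^{-,a}_T\rangle|\leq CT\|h\|_\infty.
\end{equation}

Next, put $d^\pm_s(z)=\sum_a\E|\eta^\pm_s(z)-\eta^{\pm,a}_s(z)|$. Lemma~\ref{lem:sim}(a) gives $d^\pm_0\leq C$. For inputs that precede round $s$, take expectations in \eqref{eq:contract}. The arrows of round $s$ together contribute at most $2K\sum_yP(y,z)=2K$, and later arrows contribute nothing. Hence
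\begin{align*}
d^+_s(z)&\leq\sum_yd^+_{s-1}(y)P(y,z)+2K,\\
d^-_s(z)&\leq\sum_yd^-_{s-1}(y)P(y,z)+2K+K\sum_{y\in B(z,D)}d^+_s(y),
\end{align*}
where the last term accounts for a change in whether $z$ is crowded. So $d^+_s\leq C(s+1)$ and $d^-_T\leq CT^2$. By \eqref{eq:ES} and \eqref{eq:pathwise},
$$
\operatorname{Var}\langle h,\eta^-_T\rangle\leq CT\|h\|_\infty\langle h,d^-_T\rangle\leq CT^3\|h\|_\infty.
$$
The mean is at least $2c_1/T$, so Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:meet}}

We may assume that $t$ is large. Put $T=\lceil t^{1/K}\rceil\leq t/4$, $\delta=t^{-3/K}$ and $c_0=c_1/8$. Then $\nu\leq c_1\delta\tau/(4T)$.

\paragraph{Part (a)} Fix a token $o$, and let $Y$ be its attached walk. We modify the process after time $T$. Each token other than $o$ that is present at time $T$ is declared \emph{protected} with probability $\delta$, independently. From then on, Cap keeps $o$ first, protected tokens next, and other tokens last, up to a total of $K$.

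In both the original and the modified process, the token counts and the position of $o$ together form a Markov chain. Given the moves in a round, the new counts are the same in both. The only difference is that the original Cap may remove $o$. Every trajectory of this chain along which $o$ survives is therefore at least as likely in the modified process. So it suffices to bound, in the modified process, the probability that $o$ is present at $x$ at time $t$ with $N_o<\nu$, and to sum over $o$.

Let
$$
h(y)=\frac1\tau\sum_{s\in I}P^{s-T}(y,Y_s).
$$
This is a probability vector, and $\|h\|_\infty\leq Ct^{-1/2}$ by \eqref{eq:heat}. Let $N^*$ count the pairs $(w,s)$ such that $w$ is protected, $s\in I$, and the walk of $w$ is at $Y_s$ at time $s$. If $o$ is present at $x$ at time $t$ and $N_o<\nu$, then $o$ is present at time $T$, $Y_t=x$, and one of the following three cases occurs.

\emph{Case 1: $\langle h,\eta_T\rangle<c_1/T$.} The process up to time $T$ is the same for every $o$. Each node holds at most $K$ tokens at time $T$, and their later steps are independent of the past. By Lemma~\ref{lem:lower}, the contribution of this case, summed over $o$, is at most
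$$
K\sum_yP^{t-T}(y,x)\cdot CT^5t^{-1/2}\leq Ct^{-1/2+5/K}.
$$

\emph{Case 2: $\langle h,\eta_T\rangle\geq c_1/T$ and $N^*<\nu$.} Condition on $Y$ and on the history up to time $T$, before protection is assigned. Then $N^*$ is a sum of independent contributions from the tokens other than $o$. Its mean is
$$
\delta\tau\bigl(\langle h,\eta_T\rangle-h(Y_T)\bigr)\geq\frac{c_1\delta\tau}{2T}\geq2\nu,
$$
and its variance is at most $C\tau^{3/2}$ by \eqref{eq:square}. The conditional probability that $N^*<\nu$ is thus at most $C\tau^{3/2}/\nu^2\leq C\tau^{-1/2}t^{8/K}$.

\emph{Case 3: some pair $(w,s)$ counted by $N^*$ has $w$ removed by time $s$.} Condition on $\eta_0$ and $Y$. Suppose that a protected token is removed at $y$ in round $r$, where $T<r\leq t$.

If it is removed by Cap, then at least $K$ protected walks are at $y$ at time $r$. Given also the history up to time $T$, the number of these walks is a sum of independent indicators with mean at most $\delta K$. The probability is therefore at most $(\delta K)^K\leq Ct^{-3}$.

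If it is removed by Thin, then at least $M$ tokens other than $o$ are in $B(y,D)$ just before that operation. Apply Lemma~\ref{lem:sparse} to the tokens other than $o$, omitting Thin in round $r$. The probability is at most $Cr^{-\kappa M}\leq CT^{-3K}\leq Ct^{-3}$.

At most $K(\Delta+1)$ tokens are at $y$ after Move. Hence the expected number of protected tokens removed at $y$ in round $r$ is at most $Ct^{-3}$. Their walks continue independently of the past. The conditional probability of Case 3 is therefore at most
$$
\sum_{s\in I}\ \sum_{T<r\leq s}\ \sum_yCt^{-3}P^{s-r}(y,Y_s)\leq C/t.
$$

Since $\sum_o\P(Y_t=x\mid\eta_0)\leq K$, summing over $o$ multiplies the bounds in Cases 2 and 3 by at most $K$. Each of the three contributions is at most $C\tau^{-1/2}t^{8/K}$, which proves (a).

\paragraph{Part (b)} Repeat the argument with no distinguished token and with $Y_s=x$ for all $s$. The modification then leaves the law of the counts unchanged. If $x$ holds no token during $I$, one of the same three cases occurs, and the same estimates bound their probabilities. \qed

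\end{document}
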